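\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\E{\mathrm{e}}
\def\di{\,\mathrm{d}}
\def\Nl{\mathcal{N}}
\def\B{\mathcal{B}}
\def\G{\mathcal{G}}
\def\bz{\mathbf{z}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\allowdisplaybreaks

\begin{center}
\Large\textbf{On a viscous fluid carrying many small rigid discs: homogenized Vlasov--Navier--Stokes system}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider $N$ rigid discs moving freely in a planar incompressible Navier--Stokes fluid with the no-slip condition. Each disc has mass of order $1/N$ and an exponentially small radius, so that its drag is also of order $1/N$. The initial positions and velocities are sampled independently from an arbitrary bounded compactly supported density. We prove that on each bounded time interval, with probability $1-O(1/N)$, the fluid velocity and all the trajectories are described by the Vlasov--Navier--Stokes system up to an error $O(\sqrt{\ln N/N})$. No cut-off, noise or smallness of the data is needed, and the separation of the discs is proved rather than assumed. After an explicit corrector is added, the gradient of the fluid velocity converges as well.
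\end{abstract}

\section{Introduction}

Sprays and dilute suspensions are commonly described by the Vlasov--Navier--Stokes system
\begin{equation}\label{vns}
\begin{aligned}
&\partial_t f+v\cdot\nabla_x f+\kappa\Div_v\big((u-v)f\big)=0,
\\
&\partial_t u+(u\cdot\nabla)u-\Delta u+\nabla p=\kappa\int (v-u)f\di v,\qquad \Div u=0.
\end{aligned}
\end{equation}
Here $f(t,x,v)$ is the distribution of the particles, $u(t,x)$ is the velocity of the fluid, and $\kappa>0$ is the drag coefficient. For the Cauchy problem see, for instance, \cite{BDGM}, \cite{HMMM}. The system is expected to be the limit of many small rigid bodies that obey Newton's laws in a viscous fluid. To prove this is a long-standing open problem, discussed in \cite{BDGR}, \cite{FLR}, \cite{HS}.

Much is known when the positions and velocities of the bodies are prescribed. The friction term in (\ref{vns}) was obtained in \cite{Al} for periodic obstacles, including planar ones, and in \cite{CH}, \cite{DGR}, \cite{Hi} for spheres with given velocities. These results do not follow the configuration in time.

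For the coupled dynamics the known results concern special regimes. In the Navier--Stokes setting of \cite{FRZ}, \cite{LT} the bodies leave no trace in the limiting fluid equation. For a stationary Stokes fluid in three dimensions, particles without inertia were treated in \cite{Ho}, \cite{Me}, particles with vanishing inertia in \cite{HS}, and monokinetic data in \cite{HMS}. The last two works are the closest to our subject. In these Stokes regimes neighbouring particles have nearly equal velocities, and this keeps them apart. For genuinely kinetic data, a limit was established in \cite{FLR} for Brownian point particles with a postulated mollified drag, and (\ref{vns}) was obtained formally from Boltzmann equations in \cite{BDGR}.

In this paper we derive (\ref{vns}) in the plane from the exact equations for $N$ discs of radius $R=R(N)<1$ in the critical regime
\begin{equation}\label{crit}
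\left|\frac{4\pi N}{|\ln R|}-\kappa\right|\leqslant N^{-1/2}.
\end{equation}
The result holds for large data and on any bounded time interval, and it comes with a rate of convergence. We know of no earlier derivation of (\ref{vns}) from the dynamics of rigid bodies in any dimension.

The main difficulty is that the discs cross each other's paths with relative velocities of order one. The closest pair is expected to pass at a distance of order $N^{-2}$, while the limiting system predicts the positions only up to the statistical error $N^{-1/2}$. A comparison with (\ref{vns}) therefore cannot exclude collisions, and at a collision the drag law fails.

We overcome this by an idea of Borisov, Bunoiu and Cardone \cite{BBC}, who studied a waveguide with exponentially small Dirichlet segments on its boundary. They compared the perturbed operator not with the homogenized one, but with an intermediate operator that retains the logarithmic capacity of the segments as a parameter. They restored the exact boundary condition by an explicit corrector and estimated the remainder by an energy identity. The resulting error is much smaller than the distance to the homogenized problem. We do the same for moving discs. Our intermediate problem contains no exponentially small scale, yet it reproduces the velocities of the discs up to $N^{-4}$. This accuracy resolves the closest encounters. For the intermediate problem we then show that the state of one particle relative to another determines its initial state in a Lipschitz way, so that very close encounters are improbable.

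Several other tools are borrowed. The corrector is a variant of the test functions in \cite{Al}, \cite{DGR}, and the energy argument is the classical weak--strong one. The comparison with independent trajectories in the maximum norm follows \cite{LP}. Integrating a singular force over an encounter by means of the distance in the phase space is an idea of \cite{HJ}. Sensitivity to the data of one particle was used for smooth mean-field dynamics in \cite{Du}.

Our argument is planar. In three dimensions the critical radius is of order $1/N$, one expects a number of near-collisions of order $N^2R^2\sim1$, and we do not settle that case.

The paper is organized as follows. Section~2 contains the setting and the results. In Section~3 we construct the corrector and compare the discs with the intermediate problem. In Section~4 we compare the intermediate problem with (\ref{vns}). In Section~5 we exclude close encounters and complete the proofs.

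\section{Setting of the problem and the main results}

We write $\|\cdot\|_q$ for the norm in $L^q(\R^2)$ and put $x^\bot:=(-x_2,x_1)$, $\nabla^\bot:=(-\partial_2,\partial_1)$. The fluid has unit density and viscosity. The discs $B_i(t):=\{x:|x-X_i(t)|\leqslant R\}$, $i=1,\ldots,N$, are homogeneous and have mass $m:=\pi R^2+N^{-1}$. The equations of motion are
\begin{equation}\label{micro}
\begin{aligned}
&\partial_t u_N+(u_N\cdot\nabla)u_N=\Div\Sigma,\quad \Div u_N=0\quad\text{in}\quad \R^2\setminus\textstyle\bigcup_i B_i(t),
\\
&u_N=V_i+\omega_i(x-X_i)^\bot\quad\text{on}\quad B_i(t),\qquad \dot X_i=V_i,
\\
&m\dot V_i=\int_{\partial B_i}\Sigma\nu\di s,\qquad
\frac{mR^2}{2}\dot\omega_i=\int_{\partial B_i}(x-X_i)^\bot\cdot\Sigma\nu\di s,
\end{aligned}
\end{equation}
where $\Sigma:=\nabla u_N+(\nabla u_N)^{T}-p_NI$ and $\nu$ is the outward normal to $B_i$.

We use (\ref{micro}) only in the following weak form. For a \emph{solution on} $[0,t_*]$ we require that $X_i\in C^1[0,t_*]$, the discs are disjoint, the field $u_N\in C([0,t_*];L^2)\cap L^2(0,t_*;H^1)$ is solenoidal in $\R^2$, and the second line of (\ref{micro}) holds. We also require, for all $t\leqslant t_*$, the energy inequality
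\begin{equation}\label{energy}
\Big[\|u_N\|_2^2+\frac1N\sum_i\Big(|V_i|^2+\frac{R^2\omega_i^2}{2}\Big)\Big]_0^t+2\int_0^t\|\nabla u_N\|_2^2\di s\leqslant0
\end{equation}
and the integral identity
\begin{equation}\label{weak}
\begin{aligned}
\Big[\int u_N\cdot\phi\di x&+\frac1N\sum_i V_i\cdot\ell_i\Big]_0^t=\frac1N\sum_i\int_0^t V_i\cdot\dot\ell_i\di s
\\
&+\int_0^t\!\!\int\big(u_N\cdot\partial_s\phi+(u_N\otimes u_N-\nabla u_N):\nabla\phi\big)\di x\di s.
\end{aligned}
\end{equation}
Here $\phi\in H^1((0,t)\times\R^2)$ is any Lipschitz solenoidal field equal to a vector $\ell_i(s)$ on each $B_i(s)$. For compatible data with $u_N(0)\in H^1$, problem (\ref{micro}) has a unique strong solution up to the first contact of two discs \cite{Sa}. It satisfies (\ref{energy}), (\ref{weak}) by integration by parts.

We fix $T>0$, a solenoidal field $u_0\in H^4(\R^2)$, and a bounded compactly supported probability density $f_0$ on $\R^4$. Let $(f,u)$ be the solution to (\ref{vns}) with these data. It satisfies
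\begin{equation}\label{reg}
u\in C([0,T];L^2)\cap L^\infty(0,T;H^1\cap W^{1,\infty}),
\end{equation}
see Remark~\ref{remreg}. The density $f(t)$ is the image of $f_0$ under the flow $\bar Z(t,z)=(\bar X,\bar V)(t,z)$ defined by
\begin{equation*}
\partial_t\bar X=\bar V,\qquad \partial_t\bar V=\bar A:=\kappa\big(u(t,\bar X)-\bar V\big),\qquad \bar Z(0,z)=z.
\end{equation*}
The functions $\bar X$, $\bar V$, $\bar A$ are bounded on $[0,T]\times\supp f_0$. Since $f\leqslant\E^{2\kappa T}\sup f_0$, the spatial density $\int f\di v$ is bounded too.

Given $\bz=(z_1,\ldots,z_N)\in\R^{4N}$, we impose the initial conditions
\begin{equation}\label{init}
(X_i,V_i)(0)=z_i,\qquad \|u_N(0)-u_0\|_2+R\max_i|\omega_i(0)|\leqslant N^{-5}.
\end{equation}
We equip $\R^{4N}$ with the probability measure $\mathbf{P}$ of density $f_0^{\otimes N}$ and denote
\begin{equation*}
\e:=\sqrt{\ln N/N}.
\end{equation*}
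Throughout the paper $N$ is large enough. The threshold for $N$ and the positive constants $C$, $c$ depend only on $T$, $\kappa$, $f_0$, $u_0$.

\begin{thm}\label{th1}
Suppose (\ref{crit}). There exists a Borel set $\G_N\subset\R^{4N}$ with $\mathbf{P}(\G_N)\geqslant1-C/N$ and the following property. If $\bz\in\G_N$ and $t_*\leqslant T$, then each solution to (\ref{micro}), (\ref{init}) on $[0,t_*]$ satisfies, for all $t\leqslant t_*$,
\begin{gather}
\min_{i\ne j}|X_i(t)-X_j(t)|\geqslant N^{-3},\label{sep}
\\
\|u_N(t)-u(t)\|_2+\max_i\big|(X_i,V_i)(t)-\bar Z(t,z_i)\big|\leqslant C\e.\label{conv}
\end{gather}
In particular, the strong solution exists on the whole of $[0,T]$.
\end{thm}

The flow $\bar Z$ is Lipschitz in $z$. Hence (\ref{conv}) gives, for the Wasserstein distance $\mathcal{W}_1$,
\begin{equation*}
\mathcal{W}_1\Big(\frac1N\sum_i\delta_{(X_i,V_i)(t)},f(t)\Big)\leqslant C\e+C\,\mathcal{W}_1\Big(\frac1N\sum_i\delta_{z_i},f_0\Big),
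\end{equation*}
and the right-hand side tends to zero in probability. The second result describes the gradient of the velocity.

\begin{thm}\label{th2}
Let $W$ be the matrix corrector defined in (\ref{W}). Under the hypotheses of Theorem~\ref{th1},
\begin{equation*}
\int_0^{t_*}\Big\|\nabla\Big(u_N-u-\sum_i W(\cdot-X_i)\big(V_i-u(t,X_i)\big)\Big)\Big\|_2^2\di t\leqslant C\e.
\end{equation*}
\end{thm}

\begin{rem}
Compatible $H^1$ data satisfying (\ref{init}) exist for each $\bz\in\G_N$. One can take $\omega_i(0)=0$ and the field (\ref{uhat}) at $t=0$.
\end{rem}

\begin{rem}\label{remreg}
The planar system (\ref{vns}) has a unique global finite energy solution for our data, see \cite{HMMM}. We recall why it satisfies (\ref{reg}). The energy inequality and the bound for $f$ give $\int f\di v\in L^\infty_tL^2_x$. They then place both $(u\cdot\nabla)u$ and the friction force in $L^{4/3}_{t,x}$, and Duhamel's formula yields $u\in L^1_tL^\infty_x$. Hence $\supp f$ stays bounded, the force belongs to $L^\infty_tL^2_x$, and $u\in L^\infty_tH^1_x$ by the planar Navier--Stokes theory. Two more applications of Duhamel's formula bound $u$ and $\nabla u$.
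\end{rem}

\section{Corrector and the intermediate problem}

This section reduces (\ref{micro}) to a problem in which each disc is replaced by a force spread over a region of polynomially small size. We put
\begin{equation*}
r:=N^{-12},\qquad L:=\ln\frac rR,\qquad \mu:=\frac{4\pi N}{L}.
\end{equation*}
By (\ref{crit}) we have $R\leqslant\E^{-cN}$ and $|\mu-\kappa|\leqslant CN^{-1/2}$. Let $\zeta$ be a smooth function equal to one on $[0,1/2]$ and to zero on $[1,\infty)$. We define
\begin{gather}
h_0(x):=\begin{cases}\dfrac{L|x|^2}{4},& |x|\leqslant R,\\[2mm]
\dfrac{|x|^2}{4}\ln\dfrac{r}{|x|}+\dfrac{|x|^2-R^2}{4}-\dfrac{R^2}{4}\ln\dfrac{|x|}{R},& |x|>R,\end{cases}\nonumber
\\
h(x):=\zeta(|x|/r)h_0(x),\qquad W:=\frac2L\big(\Delta h\,I-\nabla^2h\big).\label{W}
\end{gather}

\begin{lem}\label{lmW}
The matrix $W$ is Lipschitz and has solenoidal columns. It equals $I$ for $|x|\leqslant R$, vanishes for $|x|\geqslant r$, and satisfies
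\begin{equation}\label{West}
\|W\|_\infty\leqslant C,\qquad \|\nabla W\|_{4/3}\leqslant Cr^{1/2},\qquad \|\nabla W\|_2^2\leqslant CN^{-1}.
\end{equation}
There exists a smooth radial function $\chi$ supported in $|x|\leqslant r$, with $\int\chi=1$ and $|\nabla^n\chi|\leqslant C_nr^{-2-n}$, such that
\begin{equation}\label{Wid}
\int\nabla(Wa):\nabla w\di x=\frac\mu N\,a\cdot\Big(\frac{1}{2\pi R}\int_{|x|=R}w\di s-\int\chi w\di x\Big)
\end{equation}
for all $a\in\R^2$ and all solenoidal $w\in H^1(\R^2)$.
\end{lem}

\begin{proof}
The function $h_0$ and its first two derivatives are continuous across $|x|=R$, and $\Delta h_0=\ln\big(r/\max\{|x|,R\}\big)$. We have $|\nabla^2h|\leqslant CL$ everywhere and $|\nabla^3h|\leqslant C/|x|$ for $R<|x|<r$. This gives all the assertions on $W$.

Let $\varsigma$ be the uniform probability measure on the circle $|x|=R$. Then $\Delta^2h=-2\pi\varsigma$ in $|x|<r/2$, and we define $\chi$ by $\Delta^2h=2\pi(\chi-\varsigma)$. It is supported in $r/2\leqslant|x|\leqslant r$, where $|\nabla^nh|\leqslant C_nr^{2-n}$. Its integral is one, since $h$ has compact support. Finally, $Wa=\frac2L\big(a\Delta h-\nabla(a\cdot\nabla h)\big)$. The gradient does not contribute to (\ref{Wid}) because $\Div w=0$. The other term contributes $-\frac2L\langle\Delta^2h,a\cdot w\rangle$, which is the right-hand side.
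\end{proof}

The \emph{intermediate problem} with data $\bz$ on $[0,t_*]$, $t_*\leqslant T$, is
\begin{equation}\label{inter}
\begin{aligned}
&\partial_tU+(U\cdot\nabla)U-\Delta U+\nabla\Pi=-\frac1N\sum_jA_j\,\chi(x-X_j),\qquad \Div U=0,
\\
&|\dot X_i-P_i|\leqslant N^{-4},\qquad \dot P_i=A_i:=\mu\big(U(t,X_i)-P_i\big),
\\
&U(0)=u_0,\qquad (X_i,P_i)(0)=z_i,
\end{aligned}
\end{equation}
for $U\in C([0,t_*];H^4)\cap C^1([0,t_*];H^2)$ and $Z_i:=(X_i,P_i)\in C^1[0,t_*]$. Because of the inequality in the second line, it has many solutions. This freedom will allow us to take the true centres of the discs as $X_i$.

\begin{lem}\label{lmcomp}
Consider a solution to (\ref{micro}), (\ref{init}) and a solution to (\ref{inter}) on $[0,t_*]$ with the same $\bz$ and the same $X_i$. Suppose (\ref{sep}) and
\begin{equation}\label{apriori}
\|U\|_\infty+\max_i|P_i|\leqslant C,\qquad \|\nabla U\|_\infty\leqslant\frac Cr,\qquad \int_0^{t_*}\|\partial_tU\|_\infty^2\di t\leqslant\frac{C}{r^2}.
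\end{equation}
Put $a_i:=P_i-U(t,X_i)$. Then
\begin{gather*}
\|u_N-U\|_2^2+\frac1N\sum_i|V_i-P_i|^2\leqslant CN^{-10}\quad\text{on}\quad[0,t_*],
\\
\int_0^{t_*}\Big\|\nabla\Big(u_N-U-\sum_iW(\cdot-X_i)a_i\Big)\Big\|_2^2\di t\leqslant CN^{-10}.
\end{gather*}
\end{lem}

\begin{proof}
Define $\psi_i$ by $\nabla^\bot\psi_i=U-U(t,X_i)$, $\psi_i(t,X_i)=0$, and let
\begin{equation}\label{uhat}
\widehat u:=U+\sum_iW(x-X_i)a_i-\sum_i\phi_i,\qquad
\phi_i:=\nabla^\bot\Big(\zeta\Big(\frac{|x-X_i|}{2R}\Big)\psi_i\Big).
\end{equation}
By (\ref{sep}) the corrections with different $i$ have disjoint supports. Hence $\widehat u=P_i$ on $B_i$, and $\widehat u$ is admissible in (\ref{weak}).

The velocities $V_i=\dot X_i$ are bounded by (\ref{inter}) and (\ref{apriori}). With $M(t):=r^{-1}+\|\partial_tU\|_\infty$ we thus have $|a_i|\leqslant C$ and $|\dot a_i|\leqslant CM$. In the disc $|x-X_i|\leqslant2R$, which supports $\phi_i$,
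\begin{equation*}
|\nabla^n\psi_i|\leqslant CR^{2-n}r^{-1},\quad n=0,1,2,\qquad |\nabla^n\partial_t\psi_i|\leqslant CR^{1-n}M,\quad n=0,1.
\end{equation*}
Therefore $|\phi_i|\leqslant CR/r$, $|\nabla\phi_i|\leqslant C/r$ and $|\partial_t\phi_i|\leqslant CM$. Together with (\ref{West}) this yields
\begin{equation}\label{corr}
\begin{gathered}
\|\widehat u\|_\infty\leqslant C,\qquad \|\widehat u-U\|_2+\sum_i\|\nabla\phi_i\|_2\leqslant CNr,
\\
\|\partial_t(\widehat u-U)\|_{4/3}\leqslant CNr^{3/2}M.
\end{gathered}
\end{equation}

Let $w:=u_N-\widehat u$. Its mean over $\partial B_i$ is $w_i:=V_i-P_i$. We multiply the first equation in (\ref{inter}) by $w$, integrate, and add the identities (\ref{Wid}) centred at $X_i$ with $a=a_i$. Since $\mu a_i=-A_i$, the terms containing $\chi$ cancel exactly, and
\begin{equation}\label{eqhat}
\int\big(\partial_t\widehat u\cdot w+(\nabla\widehat u-\widehat u\otimes\widehat u):\nabla w\big)\di x+\frac1N\sum_i\dot P_i\cdot w_i=\mathcal{R},
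\end{equation}
where
\begin{equation*}
\mathcal{R}:=\int\Big(\partial_t(\widehat u-U)\cdot w-\Big(\widehat u\otimes\widehat u-U\otimes U+\sum_i\nabla\phi_i\Big):\nabla w\Big)\di x.
\end{equation*}
By (\ref{corr}) and the embedding $H^1\subset L^4$ we have $|\mathcal{R}|\leqslant CNr^{3/2}M\|w\|_{H^1}$.

Denote $\mathcal{E}:=\|w\|_2^2+\frac1N\sum_i|w_i|^2$ and expand the squares. We apply (\ref{energy}) to the terms quadratic in $(u_N,V_i)$ and (\ref{weak}) with $\phi=\widehat u$ to the mixed terms, and then use (\ref{eqhat}). The fields are solenoidal, so the convective terms combine into
\begin{equation*}
-\int\big(u_N\otimes u_N:\nabla\widehat u+\widehat u\otimes\widehat u:\nabla w\big)\di x=\int\big((w\cdot\nabla)w\big)\cdot\widehat u\di x.
\end{equation*}
The initial rotational energy is at most $N^{-10}$ by (\ref{init}). We obtain
\begin{equation*}
\mathcal{E}(t)+2\int_0^t\|\nabla w\|_2^2\di s\leqslant\mathcal{E}(0)+N^{-10}+2\int_0^t\big(\|\widehat u\|_\infty\|w\|_2\|\nabla w\|_2+|\mathcal{R}|\big)\di s.
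\end{equation*}
Here $\mathcal{E}(0)\leqslant CN^{-10}$ and $\int_0^{t_*}N^2r^3M^2\di t\leqslant CN^2r=CN^{-10}$. Gronwall's lemma gives $\mathcal{E}(t)+\int_0^t\|\nabla w\|_2^2\di s\leqslant CN^{-10}$. It remains to use (\ref{corr}).
\end{proof}

\section{Convergence for the intermediate problem}

Here we show that for most $\bz$ all solutions to (\ref{inter}) are close to the solution of (\ref{vns}) and satisfy (\ref{apriori}). No separation of the particles is needed for this.

Let $\mathbb{P}$ be the Leray projector and $K(\tau,x)$ the kernel of $\E^{\tau\Delta}\mathbb{P}$. It satisfies $|\nabla^nK|\leqslant C_n(\tau+|x|^2)^{-1-n/2}$, see \cite[Ch. 11]{LR}. For $K_r:=K*\chi$ we have
\begin{gather}
|\nabla^nK_r(\tau,x)|\leqslant C_n(\tau+r^2+|x|^2)^{-1-n/2},\label{K1}
\\
|K_r(\tau,x)-K_r(\tau,y)|\leqslant C|x-y|\big(\tau+r^2+\min\{|x|,|y|\}^2\big)^{-3/2}.\label{K2}
\end{gather}
Indeed, if $\tau\geqslant r^2$ or $|x|\geqslant2r$, then (\ref{K1}) follows from the bound for $K$. Otherwise it follows from $\int|\xi|^n|\widehat\chi(\xi)|\di\xi\leqslant C_nr^{-2-n}$. To get (\ref{K2}), we join $x$ and $y$ by a path of length at most $C|x-y|$ that avoids the open disc of radius $\min\{|x|,|y|\}$ about the origin.

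The operator $\Nl[F](t):=-\int_0^t\E^{(t-s)\Delta}\mathbb{P}\Div F(s)\di s$ satisfies
\begin{equation}\label{Nest}
\|\Nl[F](t)\|_{q_2}\leqslant C\int_0^t(t-s)^{-\frac12-\frac1{q_1}+\frac1{q_2}}\|F(s)\|_{q_1}\di s,\qquad q_1\leqslant q_2\leqslant\infty.
\end{equation}
Duhamel's formula reads
\begin{equation}\label{duh}
U=\E^{t\Delta}u_0+\Nl[U\otimes U]-\B_N,\qquad u=\E^{t\Delta}u_0+\Nl[u\otimes u]-\B,
\end{equation}
where
\begin{align*}
\B_N(t,x)&:=\frac1N\sum_j\int_0^tK_r\big(t-s,x-X_j(s)\big)A_j(s)\di s,
\\
\B(t,x)&:=\int_0^t\!\!\int K\big(t-s,x-\bar X(s,z)\big)\bar A(s,z)f_0(z)\di z\di s.
\end{align*}

We introduce the notation
\begin{equation*}
\delta:=N^{-1/2}\ln N,\qquad q:=\frac{200}{99},\qquad k(\tau):=\tau^{-1/2}+\frac{N^{-1/4}}{\tau+r^2}.
\end{equation*}
For $\lambda\geqslant1$ we have
\begin{equation}\label{kint}
\int_0^T\E^{-\lambda\tau}k(\tau)\di\tau\leqslant C(\lambda^{-1/2}+N^{-1/5}).
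\end{equation}
Consequently, for bounded functions $y\geqslant0$,
\begin{equation}\label{gron}
y(t)\leqslant y_0(t)+C\int_0^tk(t-s)y(s)\di s\quad\text{implies}\quad\|y\|\leqslant C\|y_0\|,
\end{equation}
both in $L^\infty(0,t_*)$ and in $L^2(0,t_*)$. To see this, multiply by $\E^{-\lambda t}$ with a large fixed $\lambda$ and apply Young's inequality.

We call numbers $m_1,\ldots,m_N\geqslant0$ \emph{$n$-sparse} if $\#\{j:m_j\leqslant\rho\}\leqslant CN\rho^n$ for all $\rho\geqslant\delta$. Note that $2$-sparse numbers are $1$-sparse. We call points $y_1,\ldots,y_N\in\R^2$ \emph{well spread} if the numbers $|x-y_j|$ are $2$-sparse uniformly in $x$.

\begin{lem}\label{lmsum}
Let $m_j$ be $1$-sparse, and let $y_j$ and $y_j'$ be two well spread families. Then
\begin{gather}
\frac1N\sum_j(\tau+r^2+m_j^2)^{-1}\leqslant Ck(\tau),\label{s1}
\\
\frac1N\sum_j|K_r(\tau,x-y_j)-K_r(\tau,x-y_j')|\leqslant\frac{C\max_j|y_j-y_j'|}{\tau^{1/2}}+\frac{C\delta^2}{\tau+r^2},\label{s2}
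\\
\Big\|\frac1N\sum_j(\tau+r^2+|\cdot-y_j|^2)^{-3/2}\Big\|_q\leqslant Ck(\tau).\label{s3}
\end{gather}
\end{lem}

\begin{proof}
Put $a:=(\tau+r^2)^{1/2}$. For $n$-sparse numbers, integration against the counting function gives
\begin{equation*}
\frac1N\sum_{m_j>\delta}(a+m_j)^{-n-1}\leqslant\frac Ca,\qquad \frac1N\sum_{m_j\leqslant\delta}(a+m_j)^{-n-1}\leqslant\frac{C\delta^n}{a^{n+1}}.
\end{equation*}
The case $n=1$ yields (\ref{s1}). In (\ref{s2}) at most $CN\delta^2$ indices have $y_j$ or $y_j'$ within distance $\delta$ of $x$, and for them we use (\ref{K1}). For the other indices we use (\ref{K2}) and the first bound with $n=2$.

The function in (\ref{s3}) has $L^1$-norm at most $C/a$ and $L^\infty$-norm at most $Ca^{-1}(1+\delta/a)^2$. Its $L^q$-norm is therefore at most
\begin{equation*}
Ca^{-1}(1+\delta/a)^{1.01}\leqslant Ca^{-1}+C\delta r^{-0.01}a^{-2}\leqslant Ck(\tau).\qedhere
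\end{equation*}
\end{proof}

We write $\bar X_j:=\bar X(\cdot,z_j)$, and similarly $\bar Z_j$, $\bar A_j$. We also let
\begin{equation*}
Y(t,x,z):=\int_0^tK_r\big(t-s,x-\bar X(s,z)\big)\bar A(s,z)\di s.
\end{equation*}
The mean of $Y$ with respect to $f_0(z)\di z$ is $\chi*\B$.

\begin{lem}\label{lmgood}
There exists a permutation invariant Borel set $\G_N'\subset(\supp f_0)^N$ with $\mathbf{P}(\G_N')\geqslant1-C/N$ such that for $\bz\in\G_N'$, $t\leqslant T$ and $x\in\R^2$ the points $\bar X_j(t)$ are well spread and
\begin{gather}
|z_i-z_j|\geqslant N^{-3/4},\quad i\ne j,\label{g2}
\\
\Big|\frac1N\sum_jY(t,x,z_j)-\chi*\B(t,x)\Big|\leqslant C\e(1+|x|)^{-3/2}.\label{g3}
\end{gather}
\end{lem}

\begin{proof}
Condition (\ref{g2}) fails with probability at most $CN^2N^{-3}$.

The number of points $\bar X_j(t)$ in a given disc of radius $2\delta$ is binomial with mean at most $C\ln^2N$. It exceeds a larger multiple of $\ln^2N=N\delta^2$ with probability at most $\E^{-\ln^2N}$. We apply this on a net of mesh $1/N$ in the bounded set of relevant $(t,x)$. Since the velocities are bounded, this controls all discs of radius $\delta$ at all times. Larger discs are handled by covering.

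The variable $(1+|x|)^{3/2}Y$ is bounded by $C\ln N$ in view of (\ref{K1}), and by $C|x|^{-1/2}$ for large $|x|$. In particular, (\ref{g3}) always holds for $|x|\geqslant N$. Its second moment is bounded by Minkowski's inequality, because $\|K_r(\tau)\|_2\leqslant C\tau^{-1/2}$ and $\bar X(s,\cdot)$ has a bounded density. By Bernstein's inequality, at a given $(t,x)$ estimate (\ref{g3}) with a constant $C_0$ fails with probability at most $4N^{-cC_0^2}$. For $|x|\leqslant N$ the Lipschitz constant of this variable in $(t,x)$ is at most a fixed power of $N$. It thus suffices to take a net of polynomial cardinality and then $C_0$ large.
\end{proof}

\begin{lem}\label{lmmf}
Let $\bz\in\G_N'$. Each solution to (\ref{inter}) satisfies
\begin{gather}
\max_i|Z_i-\bar Z_i|+\|U-u\|_\infty+\|U-u\|_2\leqslant C\e\quad\text{on}\quad[0,t_*],\label{mf}
\\
\int_0^{t_*}\|\nabla(U-u)\|_2^2\di t\leqslant C\e.\label{mf2}
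\end{gather}
In particular, $U$, $Z_i$, $\dot X_i$, $A_i$ are bounded by $C$, and the points $X_j(t)$ are well spread.
\end{lem}

\begin{proof}
The function $D(t):=\max_i|Z_i-\bar Z_i|+\|U-u\|_\infty$ is continuous and vanishes at zero. As long as $D\leqslant\delta$, the points $X_j$ are well spread and $|A_j-\bar A_j|\leqslant C(D+\e)$, since $u$ is Lipschitz. We decompose
\begin{equation}\label{dec}
\B_N-\B=\Big(\B_N-\frac1N\sum_jY(\cdot,z_j)\Big)+\Big(\frac1N\sum_jY(\cdot,z_j)-\chi*\B\Big)+(\chi*\B-\B).
\end{equation}
By (\ref{K1}), (\ref{s1}) and (\ref{s2}) the first term is at most
\begin{equation*}
C\int_0^tk(t-s)\big(D(s)+\e\big)\di s+C\delta^2\ln N.
\end{equation*}
The second term is controlled by (\ref{g3}). The friction force in (\ref{vns}) is bounded and compactly supported, so $|\nabla\B|\leqslant C(1+|x|)^{-3}$ and the third term is at most $Cr(1+|x|)^{-3}$. Using (\ref{duh}), (\ref{Nest}) and the equations for $Z_i$ and $\bar Z_i$, we get
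\begin{equation*}
D(t)\leqslant C\e+C\int_0^tk(t-s)D(s)\di s.
\end{equation*}
Hence $D\leqslant C\e\leqslant\delta/2$ by (\ref{gron}). By continuity this holds on all of $[0,t_*]$.

For large $|x|$ the first term in (\ref{dec}) is now at most $C\e|x|^{-2}$, by (\ref{K1}) and (\ref{K2}). Thus $\|\B_N-\B\|_2\leqslant C\e$, and the $L^2$-bound in (\ref{mf}) follows from (\ref{duh}), (\ref{Nest}), (\ref{gron}). Finally, the forces in the equations for $U$ and $u$ are bounded in $L^1(\R^2)$. The energy identity for $U-u$ therefore bounds the integral in (\ref{mf2}) by $C\sup_t(\|U-u\|_2^2+\|U-u\|_\infty)$.
\end{proof}

\begin{lem}\label{lmreg}
Let $\bz\in\G_N'$. Each solution to (\ref{inter}) satisfies (\ref{apriori}) and
\begin{equation}\label{lip}
\|\nabla(U+\B_N)\|_\infty\leqslant C,\qquad |U(t,x)-U(t,x')|\leqslant C|x-x'|+C\delta^2\ln N.
\end{equation}
\end{lem}

\begin{proof}
By (\ref{K1}) and (\ref{s3}) we have $\|\nabla\B_N\|_q\leqslant C$ and $\|\nabla\B_N\|_\infty\leqslant C/r$. We differentiate (\ref{duh}) in $x$. Estimates (\ref{Nest}) with $q_1=q_2=q$ and (\ref{gron}) give $\|\nabla U\|_q\leqslant C$. Since $q>2$, estimate (\ref{Nest}) with $q_1=q$, $q_2=\infty$ then gives the first bound in (\ref{lip}), and hence $\|\nabla U\|_\infty\leqslant C/r$. The second bound in (\ref{lip}) follows from the first one and (\ref{s2}) with $y_j=X_j(s)$, $y_j'=X_j(s)+x-x'$.

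Next we pass to the variable $\tau=t-s$ in (\ref{duh}) and differentiate in $t$:
\begin{align*}
\partial_tU={}&\E^{t\Delta}\big(\Delta u_0-\mathbb{P}\Div(u_0\otimes u_0)\big)+\Nl[\partial_t(U\otimes U)]
\\
&-\frac1N\sum_jK_r\big(t,x-X_j(0)\big)A_j(0)-\frac1N\sum_j\int_0^t\big(K_r\dot A_j-(\dot X_j\cdot\nabla K_r)A_j\big)\di s.
\end{align*}
In the last integral $K_r$ is evaluated at $(t-s,x-X_j(s))$. The first term is bounded since $u_0\in H^4$. With $y:=\|\partial_tU\|_\infty$ we have $|\dot A_j|\leqslant C(y+r^{-1})$, and so
\begin{equation*}
y(t)\leqslant\frac Cr+\frac{C}{t+r^2}+C\int_0^tk(t-s)y(s)\di s.
\end{equation*}
By (\ref{gron}) the norm of $y$ in $L^2(0,t_*)$ is at most $C/r$.
\end{proof}

\section{Minimal distance between the particles}

In this section we establish (\ref{sep}) for the intermediate problem and deduce Theorems~\ref{th1} and~\ref{th2}. For a solution to (\ref{inter}) with $\bz\in\G_N'$ we denote
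\begin{equation*}
m_{ij}:=\min_{t\leqslant t_*}|X_i(t)-X_j(t)|,\qquad \sigma_{ij}(t):=\frac{1}{N\big(r+|X_i(t)-X_j(t)|\big)}.
\end{equation*}

\begin{lem}\label{lmenc}
For each $i$ the numbers $m_{ij}$, $j=1,\ldots,N$, are $1$-sparse, and
\begin{equation}\label{enc}
\max_{j\ne i}\int_0^{t_*}\sigma_{ij}\di t\leqslant N^{-1/5},\qquad \sum_{j\ne i}\int_0^{t_*}\sigma_{ij}\di t\leqslant C.
\end{equation}
\end{lem}

\begin{proof}
Let $\delta\leqslant\rho\leqslant1$. If $m_{ij}\leqslant\rho$, then $|X_i-X_j|\leqslant C\rho$ at one of at most $C/\rho$ times in $\rho\mathbb{Z}\cap[0,t_*]$. Each such time accounts for at most $CN\rho^2$ indices. This proves the first assertion.

For $j\ne i$ put $d_{ij}:=|z_i-z_j|$ and $\Xi:=Z_i-Z_j$. By (\ref{lip}) we have $|\dot\Xi|\leqslant C|\Xi|+C\delta^2\ln N$, and $\delta^2\ln N=o(d_{ij})$ by (\ref{g2}). Gronwall's lemma, used in both directions of time, gives
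\begin{equation*}
|\Xi|\geqslant cd_{ij},\qquad |\dot\Xi|\leqslant Cd_{ij}.
\end{equation*}
We split $[0,t_*]$ into a bounded number of intervals on which $\Xi$ oscillates by at most $cd_{ij}/8$. On each of them either $|X_i-X_j|\geqslant cd_{ij}/4$, or $(\dot X_i-\dot X_j)\cdot e\geqslant cd_{ij}/4$ for a fixed unit vector $e$. In the second case we take $(X_i-X_j)\cdot e$ as the variable of integration. In both cases
\begin{equation}\label{pair}
\int_0^{t_*}\sigma_{ij}\di t\leqslant\frac{C\ln N}{Nd_{ij}}.
\end{equation}
With (\ref{g2}) this proves the first bound in (\ref{enc}).

Since the points $X_j(t)$ are well spread, the sum of $\sigma_{ij}(t)$ over $j$ with $m_{ij}>\delta$ is bounded for each $t$. There are at most $CN\delta$ other indices, and the numbers $d_{ij}$ are $2$-sparse. We split these indices according to whether $d_{ij}\leqslant\delta$, $\delta<d_{ij}\leqslant\delta^{1/2}$ or $d_{ij}>\delta^{1/2}$. By (\ref{pair}) their total contribution is at most
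\begin{equation*}
C\ln N\big(\delta^2N^{3/4}+\delta^{1/2}+\delta\cdot\delta^{-1/2}\big)\leqslant C.\qedhere
\end{equation*}
\end{proof}

The next lemma is the main step. It says that a change in the initial state of one particle cannot be compensated by the response of the fluid and of the other particles.

\begin{lem}\label{lmstab}
Consider two solutions to (\ref{inter}) on $[0,t_*]$ with data $\bz,\widetilde\bz\in\G_N'$, the second one marked by a tilde. Let $\beta:=\max_{j\geqslant2}|z_j-\widetilde z_j|+N^{-4}$. Then
\begin{equation*}
|z_1-\widetilde z_1|\leqslant C\big|(Z_1-Z_2)(t_*)-(\widetilde Z_1-\widetilde Z_2)(t_*)\big|+C\beta.
\end{equation*}
\end{lem}

\begin{proof}
We mark differences by a circle, so that $U^\circ:=U-\widetilde U$, and so on. Let $\lambda\geqslant1$. Until $\lambda$ is fixed, the constants do not depend on it. We put
\begin{equation*}
\langle g\rangle:=\int_0^{t_*}\E^{-\lambda t}|g(t)|\di t,\quad
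\alpha_j:=\langle A_j^\circ\rangle+\lambda\big(|z_j^\circ|+2N^{-4}\big),\quad
\alpha:=\max_{j\geqslant2}\alpha_j.
\end{equation*}
The second line of (\ref{inter}) implies
\begin{equation}\label{kin}
|P_j^\circ|,\ |\dot X_j^\circ|\leqslant\E^{\lambda t}\alpha_j,\qquad
|X_j^\circ|\leqslant2\lambda^{-1}\E^{\lambda t}\alpha_j,\qquad
\langle P_j^\circ\rangle\leqslant\lambda^{-1}\alpha_j.
\end{equation}

We first estimate the fluid velocity. We subtract the formulas (\ref{duh}) for the two solutions and use (\ref{Nest}), (\ref{K1}), (\ref{K2}) and (\ref{s3}). With $\tau=t-s$ this gives
\begin{align*}
\|U^\circ(t)\|_q\leqslant C\int_0^t\Big(&\tau^{-\frac12}\|U^\circ(s)\|_q+\tau^{\frac1q-1}\frac1N\sum_j|A_j^\circ(s)|
\\
&+k(\tau)\max_{j\geqslant2}|X_j^\circ(s)|+\frac1N(\tau+r^2)^{\frac1q-\frac32}|X_1^\circ(s)|\Big)\di s.
\end{align*}
The integral of $(\tau+r^2)^{1/q-3/2}$ is at most $Cr^{-0.01}=CN^{0.12}$. For large $\lambda$ the first term can be absorbed, and we find
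\begin{equation}\label{Udiff}
\big\langle\|U^\circ\|_q\big\rangle\leqslant C\lambda^{-1/3}\alpha+CN^{-1/2}\alpha_1.
\end{equation}

Next we estimate $A_i^\circ=\mu\big(U(t,X_i)-\widetilde U(t,\widetilde X_i)-P_i^\circ\big)$. Let $S_{ij}:=\sigma_{ij}+\widetilde\sigma_{ij}$ and $S_i:=1+\sum_{j\ne i}S_{ij}$. We claim that
\begin{equation}\label{Adiff}
|A_i^\circ|\leqslant C\big(|P_i^\circ|+S_i|X_i^\circ|+g_i\big),
\end{equation}
where
\begin{align*}
g_i(t):={}&\int_0^t\tau^{-\frac12-\frac1q}\|U^\circ(s)\|_q\di s+\frac1N\sum_j\int_0^t\frac{|A_j^\circ(s)|\di s}{\tau+r^2+m_{ij}^2}
\\
&+\frac{\E^{\lambda t}}{\lambda}\sum_{j\ne i}S_{ij}(t)\alpha_j+\frac{\E^{\lambda t}}{N}\alpha_i.
\end{align*}
By (\ref{lip}) and (\ref{Nest}), the part $U+\B_N$ of the velocity contributes $C|X_i^\circ|$ and the first term of $g_i$. For the part $\B_N$ we note that the velocities are bounded, so
\begin{equation*}
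\tau+|X_i(t)-X_j(s)|^2\geqslant c\big(\tau+|X_i(t)-X_j(t)|^2\big),
\end{equation*}
and likewise for the second solution. By (\ref{K1}), the change of the amplitudes $A_j$ then gives the second term of $g_i$. By (\ref{K2}), the change of the argument of $K_r$ in a term with $j\ne i$ gives at most
\begin{equation*}
CS_{ij}(t)\Big(|X_i^\circ(t)|+\max_{s\leqslant t}|X_j^\circ(s)|\Big).
\end{equation*}
For $j=i$ the argument changes by $|X_i^\circ(t)-X_i^\circ(s)|\leqslant\tau\E^{\lambda t}\alpha_i$, and (\ref{K2}) gives the last term of $g_i$. In view of (\ref{kin}) this proves (\ref{Adiff}).

We apply (\ref{Udiff}) to the first term of $g_i$. In the second term we use (\ref{s1}) and (\ref{kint}) for $j\geqslant2$, while $j=1$ contributes at most $CN^{-1}\alpha_1\ln N$. In the third term we use (\ref{enc}). Thus, for every $i$,
\begin{equation}\label{gi}
\langle g_i\rangle\leqslant C\big(\lambda^{-1/3}+N^{-1/5}\big)\alpha+CN^{-1/5}\alpha_1.
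\end{equation}
Moreover, $\langle P_i^\circ\rangle+\langle S_iX_i^\circ\rangle\leqslant C\lambda^{-1}\alpha_i$ by (\ref{kin}) and (\ref{enc}). Hence (\ref{Adiff}) for $i\geqslant2$ yields
\begin{equation*}
\alpha\leqslant C\big(\lambda^{-1/3}+N^{-1/5}\big)\alpha+CN^{-1/5}\alpha_1+2\lambda\beta.
\end{equation*}
We fix $\lambda$ so large that the first term can be absorbed. Then (\ref{kin}) and (\ref{gi}) give
\begin{equation}\label{others}
\alpha+|Z_2^\circ(t_*)|+\int_0^{t_*}g_1\di t\leqslant CN^{-1/5}\alpha_1+C\beta.
\end{equation}

It remains to treat the first particle. By (\ref{Adiff}) we have $|\dot Z_1^\circ|\leqslant CS_1|Z_1^\circ|+Cg_1+2N^{-4}$, and $\int_0^{t_*}S_1\di t\leqslant C$. We apply Gronwall's lemma backwards from $t_*$ and substitute the result into (\ref{Adiff}). Using (\ref{others}), we obtain
\begin{align*}
\alpha_1&\leqslant C\max_t|Z_1^\circ|+C\int_0^{t_*}g_1\di t+C\beta
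\\
&\leqslant C|Z_1^\circ(t_*)-Z_2^\circ(t_*)|+CN^{-1/5}\alpha_1+C\beta.
\end{align*}
We absorb the term with $\alpha_1$ and recall that $|z_1^\circ|\leqslant\alpha_1$.
\end{proof}

\begin{lem}\label{lmsep}
There exists a Borel set $\G_N\subset\G_N'$ with $\mathbf{P}(\G_N)\geqslant1-C/N$ such that every solution to (\ref{inter}) with $\bz\in\G_N$ satisfies (\ref{sep}).
\end{lem}

\begin{proof}
Put $\rho:=N^{-3}$. Suppose that a solution with $\bz\in\G_N'$ has $|X_1(t)-X_2(t)|<\rho$ at some time $t$. Let $t'$ be the last point of $\rho\mathbb{Z}$ not exceeding $t$. Then $(Z_1-Z_2)(t')$ belongs to the set $\{(x,v):|x|\leqslant C\rho,\ |v|\leqslant C\}$. We cover this set by $C\rho^{-2}$ cubes $Q\subset\R^4$ of side $\rho$. We also partition the space of $(z_2,\ldots,z_N)$ into cubes $Q'$ of side $\rho$.

Fix $t'$, $Q$ and $Q'$. Consider all $\bz\in\G_N'\cap(\R^4\times Q')$ that admit a solution on $[0,t']$ with $(Z_1-Z_2)(t')\in Q$. By Lemma~\ref{lmstab} their first components lie in one ball of radius $C\rho$. Since $f_0$ is bounded, the product of this ball and $Q'$ has probability at most $C\rho^4\,\mathbf{P}(\R^4\times Q')$. Summing over $Q'$, $Q$ and $t'$ gives
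\begin{equation*}
C\rho^4\cdot\rho^{-2}\cdot\rho^{-1}=C\rho.
\end{equation*}
We remove all these products from $\G_N'$ and do the same for each pair of indices. The removed set has probability at most $CN^2\rho=C/N$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th1} and~\ref{th2}]
Take $\bz\in\G_N$ and a solution to (\ref{micro}), (\ref{init}) on $[0,t_*]$. With its trajectories $X_i$ regarded as given, we solve the equations for $(U,P_i)$ in (\ref{inter}), omitting the inequality. Evaluation at a point is continuous on $H^4$ and $\chi$ is smooth. The contraction principle for (\ref{duh}) therefore gives a local solution with the required regularity. Since $\|U\otimes U\|_{H^4}\leqslant C\|U\|_\infty\|U\|_{H^4}$, it can be continued as long as $\|U\|_\infty$ and $P_i$ stay bounded.

Let $t_1$ be the supremum of $t\leqslant t_*$ such that this solution exists on $[0,t]$ and $\max_i|V_i-P_i|\leqslant N^{-4}$ there. On each such interval we have a solution to (\ref{inter}). It satisfies (\ref{apriori}) by Lemma~\ref{lmreg} and (\ref{sep}) by Lemma~\ref{lmsep}. Lemma~\ref{lmcomp} then gives
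\begin{equation*}
\max_i|V_i-P_i|\leqslant CN^{-9/2}\leqslant\tfrac12N^{-4}.
\end{equation*}
By continuation and continuity, $t_1=t_*$, and all these estimates hold on $[0,t_*]$. This proves (\ref{sep}). Estimate (\ref{conv}) follows from Lemma~\ref{lmcomp} and (\ref{mf}).

By (\ref{mf}) we also have $|a_i-V_i+u(t,X_i)|\leqslant C\e$. The matrices $W(\cdot-X_i)$ have disjoint supports, so (\ref{West}) yields
\begin{equation*}
\Big\|\nabla\sum_iW(\cdot-X_i)\big(a_i-V_i+u(t,X_i)\big)\Big\|_2^2\leqslant C\e^2.
\end{equation*}
Together with Lemma~\ref{lmcomp} and (\ref{mf2}) this proves Theorem~\ref{th2}.
\end{proof}

\end{document}
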